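# Dynamics of critical circle maps: dependence of the scaling on the exponent

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the closest returns of two critical circle maps with the same irrational rotation number and arbitrary real critical exponents. Their rate of decay $\sigma(\alpha)$ is a strictly decreasing function of the exponent $\alpha$. More precisely, $(\sqrt\alpha+1)^2\sigma(\alpha)$ is non-increasing and $(\sqrt\alpha-1)^2\sigma(\alpha)$ is non-decreasing. This gives the asymptotics as $\alpha\to\infty$ and, for bounded type, an explicit bound on the regularity of the conjugacy with the rotation.

## 1. Introduction

By a *critical circle map of exponent* $\alpha>1$ we mean an orientation preserving circle homeomorphism $f$ which is a $C^\infty$ local diffeomorphism off one point $c$, and equals $x\mapsto x|x|^{\alpha-1}$ in suitable $C^\infty$ charts at $c$ and $f(c)$. If the rotation number $\rho$ is irrational, with convergents $p_n/q_n$, put
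$$L_n(f)=-\log\operatorname{dist}(f^{q_n}(c),c).$$

Shenker [Sh] observed that for cubic maps with golden mean rotation number the closest returns shrink by a universal factor $1.2885\ldots$ For odd integer exponents, universality is now a theorem (see [dFdM, KY, GMdM]). Gorbovickis and Yampolsky [GY] extended the bounded type theory to nearby exponents, and Jonker and Rand [JR] studied exponents close to $1$. Fixed points of renormalization exist for all real exponents [EE, E].

Much less is known about how different universality classes compare. Computations [DGK] indicate that the scaling factor decreases with $\alpha$ and that its $\alpha$-th power has a finite limit. Levin and Świątek [LS] proved the existence of a high-degree limit in the golden mean case by holomorphic methods. To our knowledge, monotonicity has remained open. We prove both properties for all real exponents and all irrational rotation numbers.

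**Theorem 1.1.** *Let $f$ and $g$ be critical circle maps with the same irrational rotation number and with exponents $1<\alpha_0\le\alpha_1$ respectively. Then*
$$\left(\frac{\sqrt{\alpha_0}-1}{\sqrt{\alpha_1}-1}\right)^2\le\liminf_{n\to\infty}\frac{L_n(g)}{L_n(f)}\le\limsup_{n\to\infty}\frac{L_n(g)}{L_n(f)}\le\left(\frac{\sqrt{\alpha_0}+1}{\sqrt{\alpha_1}+1}\right)^2 .$$

By the real bounds, $\sigma=\limsup L_n(f)/n$ is positive and finite. By the case $\alpha_0=\alpha_1$, it depends only on $\rho$ and the exponent, so we denote it $\sigma_\rho(\alpha)$. Whenever the ratio of consecutive closest return distances converges, its limit is $e^{\sigma}$.

**Corollary 1.2.** *For every irrational $\rho$, the function $\sigma_\rho$ is continuous and strictly decreasing on $(1,\infty)$. There is $S_\rho\in(0,\infty)$ such that*
$$\frac{S_\rho}{(\sqrt\alpha+1)^2}\le\sigma_\rho(\alpha)\le\frac{S_\rho}{(\sqrt\alpha-1)^2}.$$
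*In particular, $\alpha\sigma_\rho(\alpha)\to S_\rho$ as $\alpha\to\infty$.*

For bounded type the comparison extends to the rotation itself.

**Corollary 1.3.** *Let $\rho$ be of bounded type. Then $\sigma_\rho$ is a homeomorphism of $(1,\infty)$ onto $(0,\limsup\frac1n\log q_n)$. If $f$ has rotation number $\rho$ and exponent $\alpha$, then*
$$\limsup_{n\to\infty}\frac{L_n(f)}{\log q_n}\le\frac4{(1+\sqrt\alpha)^2}.$$
*Hence the conjugacy from the rotation to $f$ is not Hölder with any exponent greater than $4/(1+\sqrt\alpha)^2$.*

Thus in the golden mean case every number in $(1,\frac{1+\sqrt5}2)$ is the scaling factor $e^\sigma$ of exactly one exponent. For cubic maps the bound on the Hölder exponent is $0.5358\ldots$ Shenker's numerical value corresponds to the exponent $0.527$ at the critical point.

The proof joins $f$ to $g$ by a path of maps and follows a periodic critical orbit along it. We measure the velocity of this orbit in the Weil–Petersson norm. The inverse of a real power map obeys a Schwarz lemma for this norm: it contracts by a definite amount at every scale around the critical point. Since the orbit is invariant, the loss must be made up by the change of the exponent. If $e^{-\ell}$ is the distance from the critical point to its neighbor in the orbit, the balance reads
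$$\sqrt\alpha\,\left|\frac{\dot\ell}{\ell}+\frac{\dot\alpha}{\alpha}\right|\le\left|\frac{\dot\ell}{\ell}\right|+o(1).\tag{1.1}$$

In §2 we collect the background. In §3 we state the main lemmas and deduce the results above. The contraction by a pure power map is computed in §4 and carried over to circle maps in §5. The main lemmas are proved in §6.

*Remark 1.* The study of deformations of a finite critical orbit through a contracting pull-back goes back to Thurston; see [T, LSvS] for infinitesimal versions. Lemma 4.1 below is an explicit counterpart of Wolpert's convexity of length functions [W], combined with McMullen's description of grafting by a Weil–Petersson gradient [McM]. We prove it directly.

*Remark 2.* We do not obtain the analogous statement for unimodal maps. A fold can almost double the energy used here.

## 2. Preliminaries

### 2.1. Notation and normal form

The circle is $\mathbb T=\mathbb R/\pi\mathbb Z$, with coordinate $\vartheta$ and projective coordinate $x=\tan\vartheta$. Rotation numbers are normalized to lie in $\mathbb R/\mathbb Z$. We write $\beta=1/\alpha$.

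Fix a vector field $X$ on $\mathbb T$, smooth off $0$, which equals $x\log|x|\,\partial_x$ for $|x|\le2$. Let $Q_\alpha$ be its flow at time $\log\alpha$. Then $Q_\alpha(x)=x|x|^{\alpha-1}$ for $|x|\le1$, and $Q_\alpha$ is a smooth local diffeomorphism off $0$.

Extend the chart at the critical point of $f$ to a circle diffeomorphism and conjugate by it. This changes $L_n$ by $O(1)$ and brings $f$ to the form
$$f=\psi\circ Q_\alpha,\qquad \psi\in\operatorname{Diff}^\infty_+(\mathbb T).\tag{2.1}$$

### 2.2. Cross-ratios

For an interval divided into three consecutive intervals $L,J,R$, put
$$\operatorname{Cr}=\frac{|L|\,|R|}{|L\cup J|\,|J\cup R|},$$
with lengths measured in $\vartheta$. The *distortion* of $f$ on such an interval is the cross-ratio of the image divided by the original one. We need the standard cross-ratio inequality with control of its constant.

**Lemma 2.1.** *For a map (2.1) there is $K$ such that the product of the distortions over any family of intervals with intersection multiplicity $m$ is at most $K^m$. The constant is uniform when $(\psi,\alpha)$ ranges over a compact set. If $\psi$ is a rotation, one can take $K\to1$ as $\alpha\to1$.*

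*Proof.* On $|\vartheta|\le\pi/4$ we have $f'=e^\phi \Pi'$, where $\Pi(\vartheta)=\vartheta|\vartheta|^{\alpha-1}$ and $\phi$ is Lipschitz. So on an interval $I$ in this region, the distortion of $f$ is at most $e^{2\operatorname{Lip}(\phi)|I|}$ times that of $\Pi$.

If $0\notin I$, the distortion of $\Pi$ is at most $1$, since $\Pi$ has negative Schwarzian derivative. In any case it is at most $(\alpha2^{\alpha-1})^2$, since on every interval the maximum of $\Pi'$ is at most $\alpha2^{\alpha-1}$ times its mean. At most $m$ intervals contain $0$.

On intervals in $|\vartheta|\ge\pi/8$, use the Lipschitz constant of $\log f'$. At most $8m$ intervals remain. On these, use the bound for the ratio of the maximum of $f'$ to its mean over arbitrary subintervals.

If $\psi$ is a rotation and $\alpha\to1$, the Lipschitz constants tend to $0$ and the other bounds tend to $1$. ∎

**Lemma 2.2.** *Adjacent gaps of a periodic orbit of period $q>3$ are comparable, with a constant depending only on $K$.*

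*Proof.* Any gap is carried to the shortest one in fewer than $q$ steps. The shortest gap and its two neighbors have cross-ratio at least $1/4$. Hence every gap and its neighbors have cross-ratio at least $1/(4K^3)$. ∎

### 2.3. Real bounds

Let $I_n$ be the closest return interval with endpoints $0$ and $f^{q_n}(0)$. The intervals $f^jI_n$, $0\le j<q_{n+1}$, and $f^jI_{n+1}$, $0\le j<q_n$, form the $n$-th dynamical partition of the circle.

**Theorem A** (Yoccoz, Herman, Świątek). *A critical circle map with irrational rotation number is topologically conjugate to the rotation. There are $C$ and $\lambda<1$ such that for all large $n$:*

1. *$C^{-1}\le|I_{n+1}|/|I_n|\le C$;*
2. *all intervals of the $n$-th partition have length at most $C\lambda^n$;*
3. *$Df^j\le C|f^jI_n|/|I_n|$ on $I_n$ for $0\le j<q_{n+1}$.*

*If the rotation number is of bounded type, the conjugacy is quasisymmetric, with a constant depending only on the type and on $K$.*

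See [Y, H, Sw, dFdM, EdF]. These facts are often stated for $C^3$ maps, but the proofs use only smoothness off the critical point and the power law. In particular, $L_n(f)\asymp n$.

### 2.4. The energy

We write $\|\cdot\|_s$ for the norm of the Sobolev space $H^s(\mathbb T)$. For a real vector field $v=\sum v_ke^{2ik\vartheta}\,\partial_\vartheta$ in $H^{3/2}$, let
$$E(v)=c_0\sum_k|k|(k^2-1)|v_k|^2 .$$
This is the Weil–Petersson form. We use the same letter for the associated bilinear form. Summing the series shows that its kernel is a multiple of $\operatorname{Re}(\sin(\vartheta-\vartheta')+i0)^{-4}$. We choose $c_0$ so that in the coordinate $x$, for compactly supported fields,
$$E(v)=\frac6\pi\operatorname{Re}\iint\frac{v(x)v(y)}{(x-y+i0)^4}\,dx\,dy=\frac1{2\pi}\int|\xi|^3|\hat v(\xi)|^2\,d\xi.\tag{2.2}$$
The pull-back of a field is $\psi^*v=(v\circ\psi)/\psi'$.

**Lemma 2.3.**

1. *For a smooth orientation preserving diffeomorphism $\psi$,*
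$$|E(\psi^*v,\psi^*w)-E(v,w)|\le C\|v\|_{1/2}\|w\|_{1/2},$$
*uniformly on compact families of $\psi$.*
2. *If the supports of $v$ and $w$ are a definite distance apart, then $|E(v,w)|\le C\|v\|_0\|w\|_0$.*
3. *If $z\in H^{3/2}$ vanishes on an $\varepsilon$-dense set and $\varepsilon$ is small, then $\|z\|_1^2\le C\varepsilon E(z)$.*

*Proof.* Changing the coordinate by $\psi$ multiplies the kernel by the square of
$$\frac{\psi'(\vartheta)\psi'(\vartheta')\sin^2(\vartheta-\vartheta')}{\sin^2(\psi(\vartheta)-\psi(\vartheta'))}.$$
This function is smooth and equals $1+O(|\vartheta-\vartheta'|^2)$. So the kernel of the difference is a smooth function times $\operatorname{Re}(\sin(\vartheta-\vartheta')+i0)^{-2}$, and the latter is a multiple of the kernel of $|D|$. Expanding the smooth function in a Fourier series gives (1).

Statement (2) holds because the kernel is smooth off the diagonal.

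For (3), combine the inequalities $\|z\|_0\le C\varepsilon\|z\|_1$, $\ \|z\|_1^3\le\|z\|_0\|z\|_{3/2}^2$ and $\|z\|_{3/2}^2\le C(E(z)+\|z\|_0^2)$. ∎

## 3. Outline of the proof

### 3.1. Main lemmas

Write the maps of Theorem 1.1 as $f=\psi_0\circ Q_{\alpha_0}$ and $g=\psi_1\circ Q_{\alpha_1}$, and choose lifts with the same translation number $\pi\rho$. For $s\in[0,1]$ put
$$\psi_s=(1-s)\psi_0+s\psi_1,\qquad\alpha(s)=\alpha_0e^{\kappa s},\qquad\kappa=\log(\alpha_1/\alpha_0),$$
and consider the lifts $F_{s,\omega}=\psi_s\circ Q_{\alpha(s)}+\omega$. A dot denotes $d/ds$.

There is a unique $\omega=\omega_n(s)$ with $F_{s,\omega}^{q_n}(0)=\pi p_n$. Denote the resulting circle map by $f_{n,s}$ and its critical orbit by $P=P_n(s)$.

The orbit does not return to $0$ before time $q_n$, and $\partial_\omega F^{q_n}_{s,\omega}(0)\ge1$. Hence $\omega_n$ is smooth. Differentiating its defining equation shows that $-\dot\omega_n$ is a weighted mean of values of $\partial_sF_{s,\omega}$. Thus $\omega_n$ and $\dot\omega_n$ are bounded uniformly in $n$ and $s$.

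Every limit of maps $f_{n,s_n}$ with $n\to\infty$ has the form (2.1) and rotation number $\rho$, so it is minimal. It follows that the longest gap of $P_n(s)$ tends to $0$ uniformly in $s$. For large $n$, let
$$x=e^{-\ell_n(s)}$$
be the first point of $P_n(s)$ to the right of $0$. Then $\ell_n\to\infty$ uniformly.

**Lemma 3.1.** *We have $\ell_n(0)=L_n(f)+O(1)$ and $\ell_n(1)=L_n(g)+O(1)$.*

**Lemma 3.2.** *The function $\ell=\ell_n(s)$ satisfies (1.1) as $n\to\infty$, uniformly in $s$.*

**Lemma 3.3.** *Let $\rho$ be of bounded type, and let $f_\alpha$ be the composition of $Q_\alpha$ with a rotation, chosen to have rotation number $\rho$. Then*
$$\lim_{\alpha\to1}\ \limsup_{n\to\infty}\left|\frac{L_n(f_\alpha)}{\log q_n}-1\right|=0 .$$

### 3.2. Proof of the main results

*Proof of Theorem 1.1.* We have $\dot\alpha/\alpha=\kappa\ge0$ and $\alpha\ge\alpha_0>1$. Solving (1.1) for $\dot\ell/\ell$ gives
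$$-\frac{\kappa\sqrt\alpha}{\sqrt\alpha-1}-o(1)\le\frac{\dot\ell_n}{\ell_n}\le-\frac{\kappa\sqrt\alpha}{\sqrt\alpha+1}+o(1).$$
Note that
$$\frac{\kappa\sqrt\alpha}{\sqrt\alpha\pm1}=\frac d{ds}\log(\sqrt\alpha\pm1)^2.$$
Integrate over $[0,1]$ and apply Lemma 3.1. ∎

*Proof of Corollary 1.2.* By Theorem 1.1, $(\sqrt\alpha+1)^2\sigma_\rho$ is non-increasing and $(\sqrt\alpha-1)^2\sigma_\rho$ is non-decreasing. This gives continuity and strict monotonicity. The ratio of these two functions tends to $1$ as $\alpha\to\infty$, so they have a common limit $S_\rho$, which lies between them. ∎

*Proof of Corollary 1.3.* By Lemma 3.3, $\sigma_\rho(\alpha)\to\limsup\frac1n\log q_n$ as $\alpha\to1$. Together with Corollary 1.2, this gives the first assertion. For the second, compare $f$ with $f_{\alpha_0}$ by Theorem 1.1 and let $\alpha_0\to1$. Finally, $|q_n\rho-p_n|<1/q_n$, so a $\gamma$-Hölder conjugacy gives $L_n(f)\ge\gamma\log q_n-C$. ∎

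## 4. The pure power map

From now on constants may depend on $f$ and $g$, but not on $n$ or $s$. In particular, they are uniform for $\alpha\in[\alpha_0,\alpha_1]$.

### 4.1. Contraction

Let $W\in H^{3/2}$ be a field supported in $|x|<1$, with $W(0)=0$. Write
$$W(\pm e^t)=\pm e^tu_\pm(t),\qquad u=\frac{u_++u_-}2,\qquad d=\frac{u_+-u_-}2,\qquad p=u'.\tag{4.1}$$
For $\alpha\ge1$ define
$$A_\alpha(\xi)=\frac{\xi^2+\alpha^{-2}}{\xi}\tanh\frac{\alpha\pi\xi}2,\qquad B_\alpha(\xi)=\xi(\xi^2+\alpha^{-2})\coth\frac{\alpha\pi\xi}2,$$
$$\mathcal A_\alpha(p)=\frac1\pi\int A_\alpha|\hat p|^2\,d\xi,\qquad\mathcal B_\alpha(d)=\frac1\pi\int B_\alpha|\hat d|^2\,d\xi .$$

**Lemma 4.1.** *For $\alpha\ge1$, the field $Q_\alpha^*W$ belongs to $H^{3/2}$, vanishes at $0$, and satisfies*
$$E(Q_\alpha^*W)=\mathcal A_\alpha(p)+\mathcal B_\alpha(d).$$
*For $\alpha\in[\alpha_0,\alpha_1]$, the loss of energy $G=E(W)-E(Q_\alpha^*W)$ satisfies*
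$$G\asymp\|p\|^2_{H^{-1/2}(\mathbb R)}+\|d\|^2_{H^{1/2}(\mathbb R)}.\tag{4.2}$$

*Proof.* First let $W$ be smooth and vanish near $0$. In the variable $t$, the kernel in (2.2) becomes $(2\sinh\frac{t-t'}2)^{-4}$ for points on the same side of $0$, and $-(2\cosh\frac{t-t'}2)^{-4}$ for points on opposite sides.

The Fourier transform of $(2\cosh\frac t2)^{-4}$ is $\pi\xi(1+\xi^2)/(6\sinh\pi\xi)$. Shifting the contour by $\pm i\pi$ shows that the transform of $\operatorname{Re}(2\sinh\frac{t+i0}2)^{-4}$ is $\cosh\pi\xi$ times this. Therefore
$$E(W)=\frac1\pi\int\xi(1+\xi^2)\left(\tanh\frac{\pi\xi}2\,|\hat u|^2+\coth\frac{\pi\xi}2\,|\hat d|^2\right)d\xi .$$
Pulling back by $Q_\alpha$ replaces $u_\pm(t)$ by $\beta u_\pm(\alpha t)$. A change of variable gives the stated formula.

Clearly $B_\alpha(\xi)$ decreases strictly in $\alpha$. For $\xi>0$ and $y=\alpha\pi\xi/2$,
$$A_\alpha(\xi)=\xi\left(1+\frac{\pi^2}{4y^2}\right)\tanh y .$$
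For fixed $\xi$, the logarithmic derivative of this expression in $y$ is
$$\frac2{\sinh2y}-\frac2{y(1+4y^2/\pi^2)},$$
which is negative because $\sinh2y>2y+\frac43y^3$. Also $A_\alpha(0)=\pi\beta/2$. Thus for $\alpha>1$ the functions $A_1-A_\alpha$ and $B_1-B_\alpha$ are positive everywhere. At infinity they are asymptotic to $(1-\beta^2)/|\xi|$ and $(1-\beta^2)|\xi|$ respectively. This proves (4.2).

The only distributions in $H^{-3/2}$ supported at $0$ are multiples of the Dirac mass. Hence smooth fields vanishing near $0$ are dense among the fields in question. Since $Q_\alpha^*$ does not increase $E$ on them, all assertions extend by continuity. ∎

We record a consequence of (4.2). On an interval $J$ of bounded length, the functions $u_\pm$ differ from the mean of $u$ over $J$ by $O(\sqrt G)$ in $H^{1/2}(J)$. Comparing overlapping intervals, we get
$$\|u_\pm-\bar u\|_{H^{1/2}[t-1,t+1]}\le C\sqrt G\,(1+|t-t_0|),\tag{4.3}$$
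whenever $\bar u$ is an average of $u$ against a bounded probability density supported within a bounded distance of $t_0$. Since $u=0$ for $t>0$, we may in particular take $\bar u=0$ and $t_0=0$.

### 4.2. Varying the exponent

A *plateau of length* $T\gg1$ is a smooth function $r$ supported in $[-T-C,0]$ and equal to $1$ on $[-T,-C]$, with all $C^k$ norms bounded independently of $T$.

**Lemma 4.2.** *Let $r$ be a plateau of length $T$, and let $M=\int pr\,dt$. Then*
$$E(W)-\mathcal A_\alpha(p-\kappa r)-\mathcal B_\alpha(d)=G+\pi\beta(2\kappa M-\kappa^2T)+O(1+\sqrt G),\tag{4.4}$$
$$\pi(1-\beta)M^2\le G\,(T+C\sqrt T).\tag{4.5}$$

*Proof.* The function $(A_\alpha(\xi)-A_\alpha(0))/\xi^2$ is bounded, and all Sobolev norms of $r''$ are bounded independently of $T$. So $(A_\alpha(D)-A_\alpha(0))r$ is bounded in $H^{1/2}(\mathbb R)$, and its pairing with $r$ is $O(\|r'\|^2_{L^2})=O(1)$. By (4.2) and Plancherel's formula,
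$$\mathcal A_\alpha(p,r)=\pi\beta M+O(\sqrt G),\qquad\mathcal A_\alpha(r)=\pi\beta T+O(1).$$
The same holds for $\mathcal A_1$, with $\beta$ replaced by $1$. Expanding the square gives (4.4).

The Cauchy–Schwarz inequality for the positive form $\mathcal A_1-\mathcal A_\alpha$ gives
$$\pi(1-\beta)|M|\le\sqrt{G\,(\pi(1-\beta)T+C)}+C\sqrt G,$$
and (4.5) follows. ∎

## 5. The energy balance

Fix a large $n$ and $s\in[0,1]$. Write $f_{n,s}=\psi\circ Q$, where $\psi=\psi_s+\omega_n(s)$ and $Q=Q_{\alpha(s)}$. Put $\ell=\ell_n(s)$ and $T=\alpha\ell$.

### 5.1. Two extensions of the velocity

The points of $P$ move with $s$, and $0$ stays fixed. Among the fields in $H^{3/2}$ which take the values of these velocities on $P$, let $v$ be the one of least energy. It exists because $\sqrt E$ is an equivalent norm on the fields vanishing on $P$. By minimality,
$$E(v,z)=0\quad\text{whenever }z\in H^{3/2}\text{ vanishes on }P.\tag{5.1}$$

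Put
$$V=\psi^*v-\dot\psi/\psi'.$$
The second term is bounded in every $C^k$, since $\dot\omega_n$ is bounded. Differentiate the relations $x_{j+1}=\psi(Q(x_j))$ along the orbit and use $\dot Q=\kappa X\circ Q$. This gives
$$V(Q(x))=Q'(x)v(x)+\kappa X(Q(x)),\qquad x\in P.\tag{5.2}$$
In particular, $V(0)=0$.

The field $X$ has infinite energy, so we truncate it. By Lemma 2.2, there is $C_0$ such that $Q(P)$ has no nonzero point in $|x|<e^{-T-C_0}$. Let $\eta$ be a smooth convex function, of fixed shape up to translations, which equals $t$ for $t\ge-T-C_0$ and is constant for $t\le-T-C_0-1$. Let $X_T$ equal $x\,\eta(\log|x|)\,\partial_x$ on $|x|\le1$ and $X$ elsewhere. Set
$$Y=V-\kappa X_T,\qquad w=Q^*Y.$$
By Lemma 4.1 and a partition of unity, $w\in H^{3/2}$. By (5.2), $w=v$ on $P$. So (5.1) gives
$$E(w)-E(v)=E(w-v).\tag{5.3}$$

Fix an even smooth cut-off $\chi$ supported in $|x|<1/2$ and equal to $1$ near $0$. We apply the notation $u_\pm,u,p,d,G$ of §4 to the field $W=\chi V$. The function
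$$r(t)=\big(\chi(e^t)\eta(t)\big)'$$
is a plateau of length $T$, and the data (4.1) of $\chi Y$ are $p-\kappa r$ and $d$. Put
$$M=\int pr\,dt,\qquad N=1+\|v\|_{1/2}+\|w\|_{1/2}.$$
In a fixed neighborhood of $0$ we have
$$w(\pm e^t)=\pm\beta e^t\,(u_\pm-\kappa\eta)(\alpha t).\tag{5.4}$$

**Lemma 5.1.** *We have*
$$G+E(w-v)+\pi\beta(2\kappa M-\kappa^2T)=O(N^2+\sqrt G).\tag{5.5}$$
*Consequently,*
$$G+E(w-v)\le C(T+N^2).\tag{5.6}$$

*Proof.* By Lemma 2.3(1), $E(v)=E(V)+O(N^2)$. Next,
$$E(V)-E(\chi V)=E\big((1-\chi)V,(1+\chi)V\big),$$
$$E(w)-E(Q^*(\chi Y))=E\big(Q^*((1-\chi)Y),\,Q^*((1+\chi)Y)\big).$$
We claim that the right-hand sides differ by $O(N^2)$.

Take a cut-off $\tilde\chi$ equal to $1$ near $0$, such that $\chi=1$ near its support. Split $1+\chi=2\tilde\chi+(1+\chi-2\tilde\chi)$. By Lemma 2.3(2), the terms with $2\tilde\chi$ are $O(\|V\|_0^2)$ and $O(\|w\|_0^2)$ respectively. In the remaining terms all fields are supported a definite distance from $0$. There $Q$ agrees with a smooth circle diffeomorphism, and $Y-V$ is bounded in every $C^k$. So Lemma 2.3(1) proves the claim.

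Thus
$$E(v)-E(w)=E(\chi V)-E(Q^*(\chi Y))+O(N^2).$$
Together with (5.3), Lemma 4.1 and (4.4), this gives (5.5). Since $|M|\le C\sqrt{GT}$ by (4.5), inequality (5.6) follows. ∎

### 5.2. The innermost point

The next lemma identifies $M$.

**Lemma 5.2.** *We have $M=\dot T+O\big(N+\sqrt G+\sqrt{E(w-v)}\big)$.*

*Proof.* The function $\eta''$ is a probability density supported near $-T$. Let $\bar u=\int u\eta''\,dt$. The difference $r'-\eta''$ is bounded and supported in a fixed interval. Integration by parts and (4.3) therefore give
$$M=-\bar u+O(\sqrt G).\tag{5.7}$$

Let $\delta=e^{-\ell}\in P$. By Lemma 2.2, there is a fixed $c>0$ such that $\delta$ is the only point of $P$ in $|x-\delta|\le c\delta$. Let $\zeta$ be the product of $(x-1)^2\log|x-1|$ and a smooth cut-off supported in $|x-1|<c$ and equal to $1$ near $1$. Then $\zeta\in H^{3/2}$ and
$$|D|^3\zeta=2\pi(\text{Dirac mass at }1)-2\pi k,$$
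where $k$ is smooth and $|k(x)|\le C(1+|x|)^{-4}$. The first moment of $|D|^3\zeta$ vanishes, so $\int xk\,dx=1$.

The field $\zeta_\delta(x)=\delta\zeta(x/\delta)$ vanishes on $P$, and its energy does not depend on $\delta$. By (5.1), $E(w,\zeta_\delta)=E(w-v,\zeta_\delta)$. Since $w(\delta)=\dot\delta$, this yields
$$-\dot\ell=\frac{w(\delta)}\delta=\int\frac{w(\delta x)}\delta\,k(x)\,dx+O\big(\sqrt{E(w-v)}\big).\tag{5.8}$$

We compare $w(\delta x)/\delta$ with $bx$, where $b=\beta(\bar u+\kappa T)$. Where (5.4) applies, their difference is
$$\beta x\,\big(u_\pm-\bar u-\kappa(\eta+T)\big)(\alpha\log|x|-T).$$
By (4.3) with $t_0=-T$, its integral against $k$ is $O(1+\sqrt G)$.

In the remaining region $|\delta x|$ is bounded below. By the decay of $k$, this region contributes $O(\delta^2(N+|b|))$. By (4.3), $|b|\le CT(1+\sqrt G)$, and $\delta^2T$ is bounded.

So the integral in (5.8) equals $b+O(N+\sqrt G)$. Up to the allowed error, we get $-\bar u=\alpha\dot\ell+\kappa T=\dot T$. Now use (5.7). ∎

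### 5.3. The smooth part is negligible

It remains to bound $N$. If it were too large, a limit would produce a measure with Jacobian $(f')^2$, that is, an automorphic measure in the sense of Douady and Yoccoz [DY]. This measure would have too little mass near the critical point.

**Lemma 5.3.** *We have $N^2=o(T)$ as $n\to\infty$, uniformly in $s$.*

*Proof.* Suppose that $N^2\ge\varepsilon T$ along a sequence $(n,s_n)$ with $n\to\infty$. Then $N\to\infty$. Passing to a subsequence, the maps $f_{n,s_n}$ converge, smoothly off $0$, to a critical circle map $f_*=\psi_*\circ Q_{\alpha_*}$ with rotation number $\rho$.

By (5.6), $G+E(w-v)\le CN^2$. By Lemma 2.3(3), $\|w-v\|_1=o(N)$. Hence the fields $z_n=v/N$ satisfy $\|z_n\|_{1/2}\to1/2$. We may assume that $z_n\to z$ weakly in $H^{1/2}$, and so strongly in $L^2$. On compact sets not containing $0$, the field $w-f_{n,s_n}^*v$ is bounded in every $C^k$. Therefore
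$$f_{n,s_n}^*z_n-z_n\to0\quad\text{in }H^{1/2}_{\rm loc}(\mathbb T\setminus\{0\}).\tag{5.9}$$

Write $[h]=\|\,|D|^{1/2}h\|_0$ and $\chi_j(x)=\chi(e^jx)$. Split $\chi_jw$ and $\chi_jV$ into pieces supported on $|x|\asymp e^{-i}$, $i\ge j$. The seminorm $[\,\cdot\,]$ is invariant under dilations of $x$. So (5.4) and (4.3) with $t_0=0$ bound the $i$-th piece by $Cie^{-i}(1+\sqrt G)$. Summing, we obtain for large $j$
$$[\chi_jw]+[\chi_jV]\le Cje^{-j}N,\qquad\|\chi_jw\|_{L^1}\le Cje^{-2j}N.\tag{5.10}$$

We claim that there is a nonzero finite measure $\mu$ such that, for all Borel sets $A$ and all large $j$,
$$\mu(f_*A)=\int_A(f_*')^2\,d\mu,\qquad\mu\{|x|\le e^{-j}\}\le Cj^2e^{-2j}.\tag{5.11}$$

*Case $z\ne0$.* By (5.9), $z\circ f_*=f_*'z$ almost everywhere. Take $\mu=|z|\,d\vartheta$ and use the $L^1$ estimate in (5.10).

*Case $z=0$.* Let $\mu$ be a weak limit of the measures $\big||D|^{1/2}z_n\big|^2d\vartheta$. It is nonzero because $\|z_n\|_0\to0$ while $\|z_n\|_{1/2}\to1/2$. The commutator of $|D|^{1/2}$ with a smooth function $a$ is bounded on $L^2$, so
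$$[az_n]^2\to\int a^2\,d\mu .$$
The estimate for $w$ in (5.10) now gives the inequality in (5.11).

The quantity $[h]^2$ is a multiple of
$$\iint\frac{(h(\vartheta)-h(\vartheta'))^2}{\sin^2(\vartheta-\vartheta')}\,d\vartheta\,d\vartheta'.$$
A smooth diffeomorphism changes this kernel by a bounded function, so composition with it changes $[h]^2$ by $O(\|h\|_0^2)$. Apply this to $h=az_n$, where $a$ vanishes near $f_*(0)$, and use (5.9). In the limit,
$$\int a^2\,d\mu=\int(a\circ f_*)^2(f_*')^2\,d\mu .$$
This is the identity in (5.11) for sets $A$ not containing $0$. In the same way,
$$\frac{[\chi_jV]^2}{N^2}\to\int\left(\frac{\chi_j}{\psi_*'}\right)^2\circ\psi_*^{-1}\,d\mu .$$
Letting $j\to\infty$ and using (5.10), we find that $\mu\{f_*(0)\}=0$. So the identity holds for all $A$, and the claim is proved.

Let $I_m$ be the closest return intervals of $f_*$. By (5.11) and Theorem A,
$$\sum_{i<q_{m+1}}\mu(f_*^iI_m)=\sum_{i<q_{m+1}}\int_{I_m}(Df_*^i)^2\,d\mu\le C\,\frac{\mu(I_m)}{|I_m|^2}\sum_{i<q_{m+1}}|f_*^iI_m|^2\le Cm^2\lambda^m .$$
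The intervals on the left, taken for two consecutive values of $m$, cover the circle. Letting $m\to\infty$ gives $\mu=0$, a contradiction. ∎

## 6. Proofs of the main lemmas

### 6.1. Proof of Lemma 3.1

It suffices to treat $s=0$. Consider the two points
$$F_{0,\omega}^{q_{n-1}}(0)-\pi p_{n-1},\qquad F_{0,\omega}^{q_n-q_{n-1}}(0)-\pi(p_n-p_{n-1}).$$
For $\omega=0$ they lie on opposite sides of $0$. The first is the endpoint of $I_{n-1}$, and the second lies between the endpoints of $I_n$ and $I_{n-2}$. By Theorem A, both are at distance comparable to $|I_n|$ from $0$.

For $\omega=\omega_n(0)$ they are the two neighbors of $0$ in $P_n(0)$, each on the same side as before. Their distances from $0$ are comparable to each other by Lemma 2.2.

Both points are increasing functions of $\omega$. So in passing from $\omega=0$ to $\omega=\omega_n(0)$, one distance grows and the other shrinks. Hence both new distances are comparable to $|I_n|$. ∎

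### 6.2. Proof of Lemma 3.2

By Lemma 5.3 and (5.6), $G+E(w-v)=O(T)$. By (4.5), the number $m=M/T$ is bounded and
$$G/T\ge\pi(1-\beta)m^2-o(1).$$
Divide (5.5) by $\pi T$ and drop the nonnegative term $E(w-v)$. We obtain
$$(1-\beta)m^2+2\beta\kappa m-\beta\kappa^2\le o(1),$$
that is,
$$m^2\le\beta(m-\kappa)^2+o(1).$$
By Lemma 5.2,
$$m=\frac{\dot T}{T}+o(1)=\frac{\dot\ell}{\ell}+\kappa+o(1).$$
Taking square roots gives (1.1). All estimates are uniform in $s$. ∎

### 6.3. Proof of Lemma 3.3

Let $h_\alpha:\mathbb R\to\mathbb R$ be the lift of the conjugacy from the rotation $y\mapsto y+\rho$ of $\mathbb R/\mathbb Z$ to $f_\alpha$, with $h_\alpha(0)=0$. We claim that
$$\frac{h_\alpha(y+\tau)-h_\alpha(y)}{h_\alpha(y)-h_\alpha(y-\tau)}\to1\quad\text{as }\alpha\to1\text{ and }\tau\to0,\text{ uniformly in }y.\tag{6.1}$$

Take any sequences $\alpha_j\to1$, $\tau_j\to0$ and $y_j$. Normalize the maps $y\mapsto h_{\alpha_j}(y_j+\tau_jy)$ by affine maps so that they fix $0$ and $1$. They are uniformly quasisymmetric by Theorem A, so a subsequence converges to a homeomorphism $H$ of $\mathbb R$.

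Fix a quadruple $Z\subset\mathbb R$, a number $a$, and $\varepsilon>0$. Since $\rho$ is of bounded type, there is $0\le k_j\le C/(\varepsilon\tau_j)$ such that $k_j\rho$ is within $\varepsilon\tau_j$ of $a\tau_j$ modulo $1$. For the same reason, the first $k_j$ rotates of the convex hull of $y_j+\tau_jZ$ have intersection multiplicity bounded independently of $j$.

Apply Lemma 2.1, where now $K\to1$. Letting $j\to\infty$ and then $\varepsilon\to0$, we get
$$\operatorname{Cr}(H(Z+a))\le\operatorname{Cr}(H(Z)).$$
As $Z$ and $a$ are arbitrary, equality holds. So $H(\cdot+a)\circ H^{-1}$ is a homeomorphism of $\mathbb R$ preserving cross-ratios, hence affine. For $a\ne0$ it has no fixed point, so it is a translation. Thus $H$ is affine, which proves (6.1).

By (6.1), for every $\varepsilon>0$ and all $\alpha$ close enough to $1$, the ratio $h_\alpha(2y)/h_\alpha(y)$ lies in $[2^{1-\varepsilon},2^{1+\varepsilon}]$ for all small $y\ne0$. Hence all limit points of $\log|h_\alpha(y)|/\log|y|$ as $y\to0$ lie in $[1-\varepsilon,1+\varepsilon]$. It remains to take $y=q_n\rho-p_n$, whose absolute value is comparable to $1/q_n$. ∎

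## References

[dFdM] E. de Faria, W. de Melo, *Rigidity of critical circle mappings I, II*, J. Eur. Math. Soc. 1 (1999); J. Amer. Math. Soc. 13 (2000).

[DGK] T. W. Dixon, T. Gherghetta, B. G. Kenny, *Universality in the quasiperiodic route to chaos*, Chaos 6 (1996).

[DY] R. Douady, J.-C. Yoccoz, *Nombre de rotation des difféomorphismes du cercle et mesures automorphes*, Regul. Chaotic Dyn. 4 (1999).

[E] H. Epstein, *Existence and properties of p-tupling fixed points*, arXiv:math-ph/0004001.

[EdF] G. Estevez, E. de Faria, *Real bounds and quasisymmetric rigidity of multicritical circle maps*, Trans. Amer. Math. Soc. 370 (2018).

[EE] J.-P. Eckmann, H. Epstein, *On the existence of fixed points of the composition operator for circle maps*, Comm. Math. Phys. 107 (1986).

[GMdM] P. Guarino, M. Martens, W. de Melo, *Rigidity of critical circle maps*, arXiv:1511.02792.

[GY] I. Gorbovickis, M. Yampolsky, *Rigidity, universality, and hyperbolicity of renormalization for critical circle maps with non-integer exponents*, arXiv:1505.00686.

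[H] M. Herman, *Conjugaison quasi-symétrique des homéomorphismes analytiques du cercle à des rotations*, manuscript.

[JR] L. Jonker, D. Rand, *Universal properties of maps of the circle with ε-singularities*, Comm. Math. Phys. 90 (1983).

[KY] D. Khmelev, M. Yampolsky, *The rigidity problem for analytic critical circle maps*, arXiv:math/0501448.

[LS] G. Levin, G. Świątek, *Common limits of Fibonacci circle maps*, Comm. Math. Phys. 312 (2012).

[LSvS] G. Levin, W. Shen, S. van Strien, *Positive transversality via transfer operators and holomorphic motions with applications to monotonicity for interval maps*, Nonlinearity 33 (2020).

[McM] C. McMullen, *Complex earthquakes and Teichmüller theory*, J. Amer. Math. Soc. 11 (1998).

[Sh] S. J. Shenker, *Scaling behavior in a map of a circle onto itself: empirical results*, Physica D 5 (1982).

[Sw] G. Świątek, *On critical circle homeomorphisms*, Bol. Soc. Brasil. Mat. 29 (1998).

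[T] M. Tsujii, *A simple proof for monotonicity of entropy in the quadratic family*, Ergodic Theory Dynam. Systems 20 (2000).

[W] S. Wolpert, *Geodesic length functions and the Nielsen problem*, J. Differential Geom. 25 (1987).

[Y] J.-C. Yoccoz, *Il n'y a pas de contre-exemple de Denjoy analytique*, C. R. Acad. Sci. Paris 298 (1984).
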